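# The Fourier dimension of smooth hypersurfaces and of subanalytic sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fourier dimension of every smooth hypersurface equals the largest number of nonzero principal curvatures at one of its points. This removes the constant rank hypothesis from a theorem of Zhu. In arbitrary codimension, we prove that the Fourier dimension of a semialgebraic or globally subanalytic set is rational and is attained by a smooth measure on an analytic submanifold of the set. We also compute the Fourier dimension of all quadratic graphs and all real-analytic surfaces in $\mathbb R^n$.

## 1. Introduction

Let $\mathcal M(X)$ be the set of nonzero finite positive Borel measures with compact support in $X\subset\mathbb R^n$. Write $\hat\mu(\xi)=\int e^{-i\xi\cdot z}d\mu(z)$ and
$$\dim_F\mu=\sup\{s\in[0,n]:\hat\mu(\xi)=O(|\xi|^{-s/2})\},\qquad \dim_FX=\sup_{\mu\in\mathcal M(X)}\dim_F\mu ,$$
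with $\dim_F\emptyset=0$. The sets in our theorems are finite unions of locally closed sets. For these, allowing all measures with $\mu(\mathbb R^n\setminus X)=0$ gives the same value: $X$ then contains a nonempty relatively open part of $\operatorname{spt}\mu$, and Lemma 2.1(a) applies.

Submanifolds are embedded, and smooth means $C^\infty$. A *smooth measure* on a submanifold $S$ is a nonzero measure $\psi\,d\mathrm{vol}_S$ with $0\le\psi\in C_c^\infty(S)$. Let $s(S)$ be the supremum of the Fourier dimensions of these measures.

### Previous results

Littman [Li] showed that a smooth hypersurface with $k$ nonzero principal curvatures at some point has Fourier dimension at least $k$. Upper bounds are harder, because they must hold for all measures. The best ones known to us are these.

- After work on cones and cylinders by Fraser, Harris and Kroon [FHK] and Zhu [Z1], Zhu [Z2] proved that a smooth hypersurface of *constant* rank $k$ has Fourier dimension $k$. This is the constant rank case of the conjecture, stated in [Z2], that the Fourier dimension counts the nonzero principal curvatures.
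- Fraser [Fr] raised the problem of relaxing the constant rank and codimension assumptions. He bounded the Fourier dimension of a $C^2$ submanifold $M\subset\mathbb R^n$ by its largest "ambient rank" $r$, provided $r/2+\dim M<n$. For hypersurfaces this requires $r\le1$.
- Denson [De] proved Zhu's upper bound for $C^2$ hypersurfaces of constant rank. He showed that nondegenerate curves in $\mathbb R^n$ have Fourier dimension $2/n$. He also characterized the smooth $d$-manifolds of Fourier dimension $d$, and showed that all others have Fourier dimension at most $d-1/3$. He conjectured [De, §3] that smooth densities may achieve the optimal decay in general.

### New results

**Theorem A.** *Let $M\subset\mathbb R^{d+1}$ be any smooth hypersurface, and let $k(p)$ be the number of nonzero principal curvatures at $p$. Then*
$$\dim_FM=\max_{p\in M}k(p).$$

Localizing Zhu's theorem does not give this. A measure may live on the closed set where the rank is not locally constant. That set can have positive area, and the rulings can oscillate wildly near it.

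**Corollary B.** *Let $M$ be the graph of a smooth map $F:U\to\mathbb R^{n-d}$, where $U\subset\mathbb R^d$ is open. Then*
$$\max_{x\in U}\min_{\omega\ne0}\operatorname{rank}D^2(\omega\cdot F)(x)\ \le\ \dim_FM\ \le\ \min_{\omega\ne0}\max_{x\in U}\operatorname{rank}D^2(\omega\cdot F)(x).$$
*In particular, if $F$ is quadratic, then $\dim_FM=\min_{\omega\neq0}\operatorname{rank}D^2(\omega\cdot F)$.*

In higher codimension, curvature alone does not determine the Fourier dimension. Our second theorem has no hypothesis on curvature, codimension or singularities. Throughout, *subanalytic* means globally subanalytic, that is, definable in $\mathbb R_{\rm an}$. This class includes all semialgebraic sets and all compact real-analytic submanifolds.

**Theorem C.** *Let $X\subset\mathbb R^n$ be nonempty and subanalytic. Then $\dim_FX$ is rational. Moreover, there are an analytic submanifold $S\subset X$ and a smooth measure $\sigma$ on $S$ with $\dim_F\sigma=\dim_FX$.*

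For surfaces this gives a formula. The Newton distance of an analytic germ in two variables is the least $t$ such that $(t,t)$ lies in its Newton polygon. Its *height* is the supremum of the Newton distance over local analytic coordinates. For a unit normal $\omega$ to a surface $M$ at $p$, let $h(p,\omega)$ be the height of the germ of $z\mapsto\omega\cdot(z-p)$ on $M$ at $p$.

**Corollary D.** *Let $M\subset\mathbb R^n$, $n\ge3$, be a connected two-dimensional analytic submanifold lying in no hyperplane. Then*
$$\dim_FM=s(M)=\frac{2}{\inf_p\sup_\omega h(p,\omega)}.$$

Finally, some regularity growing with the rank is necessary in Theorem A, even when the rank is constant.

**Proposition E.** *For all integers $m\ge2$ and $d>2m$, there is a $C^m$ hypersurface in $\mathbb R^{d+1}$ whose principal curvatures are all positive and whose Fourier dimension is at most $2m$.*

We leave two questions open. The first is whether the upper bound in Theorem A holds for $C^2$ hypersurfaces of variable rank. The second is whether $S$ in Theorem C can always be taken open in $X$ when $X$ is an analytic manifold.

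## 2. Localization

Put $N_0=2n+1$. The following lemma is standard; compare [EPS].

**Lemma 2.1.** *Let $\mu\in\mathcal M(\mathbb R^n)$.*

*(a) If $|\hat\mu(\xi)|\lesssim(1+|\xi|)^{-\gamma}$ with $0\le\gamma\le n$, then $|\widehat{b\mu}(\xi)|\lesssim\|b\|_{C^{N_0}}(1+|\xi|)^{-\gamma}$. The norm is taken on a fixed neighbourhood of $\operatorname{spt}\mu$.*

*(b) If $\operatorname{spt}\mu$ is covered by countably many $\sigma$-compact sets $X_i$, then $\dim_F\mu\le\sup_i\dim_FX_i$.*

*Proof.* (a) After multiplying $b$ by a fixed cutoff, $|\hat b(\eta)|\lesssim\|b\|_{C^{N_0}}(1+|\eta|)^{-N_0}$. Now use $\widehat{b\mu}=(2\pi)^{-n}\hat b*\hat\mu$ and $(1+|\xi-\eta|)^{-\gamma}\le(1+|\xi|)^{-\gamma}(1+|\eta|)^\gamma$.

(b) By Baire's theorem, some $X_i$ contains a nonempty relatively open part of $\operatorname{spt}\mu$. Multiply $\mu$ by a bump function and apply (a). ∎

## 3. Smooth hypersurfaces

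We replace the pointwise rank of the Hessian by the rank of its Taylor series. Let $f$ be smooth near $0\in\mathbb R^d$ and let $H=D^2f$. The *formal rank* of $f$ at $0$ is the rank of the Taylor series of $H$ over the fraction field $\mathbb K$ of $\mathbb R[[x_1,\dots,x_d]]$. It is at most the maximum of $\operatorname{rank}H$ on any neighbourhood of $0$.

A function is *flat* if its Taylor series at $0$ vanishes. We write $B_r=B(0,r)$, and $O(r^\infty)$ means $O_N(r^N)$ for every $N$. The orthogonal projection onto $K$ is $\Pi_K$.

We use one fact from semialgebraic geometry [YC, Chapter 5]. In a semialgebraic family of subsets of a fixed ball, every member of dimension at most $k$ can be covered by $O(\rho^{-k})$ balls of radius $\rho\le1$, uniformly in the family. Combining this with Taylor approximation is an idea of Yomdin.

**Proposition 3.1.** *Let $f$ have formal rank $k$ at $0$, and let $A\ge2$ be an integer. There is a constant $C$ such that, for all small $r$ and $\rho=r^A$, there are at most $C\rho^{-k}$ affine $(d-k)$-planes $L$, with affine functions $\ell_L$, satisfying:*

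1. *the $C\rho$-neighbourhoods of the planes cover $B_r$;*
2. *$|f(z)-\ell_L(z)|\le C(\rho^2+\operatorname{dist}(z,L)^2)$ for all $z\in B_{2r}$.*

*Proof.* If $k=0$, then $f$ is affine up to a flat function, and we take $L=\mathbb R^d$. If $k=d$, take a $\rho$-net of points and the tangent affine functions.

Let $0<k<d$. Constants may depend on $f$ and $A$. After permuting coordinates, some $k$ rows of $H$ form a matrix $R=(P\ \ Q)$, where $P$ is $k\times k$ and $\Delta=\det P$ is not flat. Put
$$w_j=(-P^{-1}Qe_j,\ e_j),\qquad 1\le j\le d-k.$$
The vector fields $\Delta w_j$ are smooth.

*Step 1: formal rulings.* This is a formal version of the classical ruling theorem [HN]. We compute in $\mathbb K$, where the $w_j$ form a basis of $\ker H$. For $u\in\mathbb K^d$, differentiating $Hw_j=0$ along $u$ gives
$$D^3f[u,w_j,\cdot]+H\partial_uw_j=0.$$
Pairing with $w_i$ gives $D^3f[u,w_j,w_i]=0$ for all $u$. Taking $u=w_i$ in the displayed identity then gives $H\partial_{w_i}w_j=0$. The last $d-k$ coordinates of $\partial_{w_i}w_j$ vanish, and $P$ is invertible over $\mathbb K$. Hence $\partial_{w_i}w_j=0$.

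Differentiating $Hw_j=0$ repeatedly along the $w_i$ therefore gives $D^{l+1}f[w_{j_1},\dots,w_{j_l},\cdot]=0$. In terms of smooth functions,
$$D^{l+1}f[\Delta w_{j_1},\dots,\Delta w_{j_l},\cdot]\ \text{ is flat for every } l\ge1. \tag{1}$$

*Step 2: approximate rulings.* Since $\Delta$ is not flat, $|\partial_e^m\Delta|\gtrsim1$ near $0$ for some unit vector $e$ and some $m\ge0$. Taking an $m$-th finite difference with step $\rho/(m+1)$ shows that every point of $B_r$ is within $\rho$ of a point where $|\Delta|\gtrsim\rho^m$. Put $b=Am+1$. For small $r$, the ball $B_r$ then lies in the $\rho$-neighbourhood of
$$\mathcal G=\{x\in B_{2r}:|\Delta(x)|\ge r^b\}.$$

For $x\in\mathcal G$ let $K_x=\ker R(x)$, let $L_x=x+K_x$, and let $\ell_x$ be the tangent affine function of $f$ at $x$. Every $v\in K_x$ equals $\sum_jv_{k+j}w_j(x)$. Dividing (1) by $\Delta(x)^l$ gives, for each $l\geq 1$,
$$D^{l+1}f(x)[v^1,\dots,v^l,\cdot]=O(r^\infty)\quad\text{for unit vectors }v^i\in K_x.$$
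Apply Taylor's theorem at $x$, to arbitrarily high order. For $y\in L_x$ with $|y|\lesssim r$ and unit $v\in K_x$, we obtain
$$|f(y)-\ell_x(y)|+|\nabla f(y)-\nabla f(x)|+|H(y)v|=O(r^\infty), \tag{2}$$
uniformly in $x\in\mathcal G$. For $z\in B_{2r}$, expand $f-\ell_x$ at the point of $L_x$ nearest to $z$. By (2), every pair $(L_x,\ell_x)$ has property 2.

*Step 3: counting the rulings.* Let $\tilde R=(\tilde P\ \ \tilde Q)$ be the Taylor polynomial of $R$ of degree $D=A+b$. Put $\tilde\Delta=\det\tilde P$ and $\tilde K_y=\ker\tilde R(y)$. For $|y|\lesssim r$, both $\tilde R-R$ and $\tilde\Delta-\Delta$ are $O(r^{D+1})$. Let
$$\Gamma=\{jr/(kD):j=0,1,\dots,kD\}^{d-k}.$$

Fix $x\in\mathcal G$. By choosing a largest Plücker coordinate, write $L_x$ as a graph with slopes at most $1$ over some set $y_J$ of $d-k$ coordinates. On $L_x$, the function $\tilde\Delta$ is a polynomial in $y_J$ of degree at most $kD$, and $|\tilde\Delta(x)|\ge r^b/2$. By Lagrange interpolation, there is a point $y=y(x)\in L_x$ with
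$$y_J\in\Gamma,\qquad |y|\lesssim r,\qquad|\tilde\Delta(y)|\gtrsim r^b.$$

For unit $v\in K_x$, (2) gives $|\tilde R(y)v|\lesssim r^{D+1}$. So the vector $v-(\tilde P(y)^{-1}\tilde R(y)v,0)$, which lies in $\tilde K_y$, is within $O(r^{D+1-b})=O(\rho)$ of $v$. As $K_x$ and $\tilde K_y$ have the same dimension, $\|\Pi_{K_x}-\Pi_{\tilde K_y}\|\lesssim\rho$.

Thus $(y(x),\Pi_{K_x})$ is within $O(\rho)$ of one of the $O(1)$ sets
$$\{(y,\Pi_{\tilde K_y}):|y|\le1,\ y_J=g,\ \tilde\Delta(y)\ne0\},\qquad |J|=d-k,\ g\in\Gamma.$$
These sets have dimension at most $k$, and they belong to a bounded semialgebraic family independent of $r$. Hence $\mathcal G$ splits into $O(\rho^{-k})$ classes, on each of which $(y(x),\Pi_{K_x})$ varies by $O(\rho)$.

Choose a representative $x^*$ in each class. For $x$ in that class, $x-y(x)\in K_x$, so
$$\operatorname{dist}(x,L_{x^*})=|(1-\Pi_{K_{x^*}})(x-y(x^*))|\lesssim\rho .$$
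The planes $L_{x^*}$ therefore have property 1. ∎

**Proof of Theorem A.** Let $k_0=\max_pk(p)$. The lower bound is Littman's theorem. Suppose that $\mu\in\mathcal M(M)$ satisfies $|\hat\mu(\xi)|\lesssim|\xi|^{-s/2}$ with $k_0<s\le d+1$. By Lemma 2.1(a) we may assume that $M$ is the graph of a smooth function $f$ with $\operatorname{rank}D^2f\le k_0$. The projection $\nu$ of $\mu$ to $\mathbb R^d$ satisfies
$$\sup_{\eta\in\mathbb R^d}\Big|\int e^{-i(\eta\cdot x+\lambda f(x))}d\nu(x)\Big|\lesssim\lambda^{-s/2}\qquad(\lambda>0). \tag{3}$$

By repeatedly choosing a dyadic subcube of largest mass, we find a point, which we take as the origin, with $\nu(B_r)\gtrsim r^d$ for all small $r$. Let $k\le k_0$ be the formal rank there. Apply Proposition 3.1 with $A(s-k)>d$.

We bound the mass near each plane by a slab estimate, in the spirit of [De, Lemma 4.1]. Fix $0\le\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. For each chosen plane $L=x^*+K$, put
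$$\chi_L(x)=\chi(x/r)\,\chi\Big(\frac{(1-\Pi_K)(x-x^*)}{C\rho}\Big).$$
This is the Fourier transform of a complex measure of total variation at most $\|\hat\chi\|_1^2$. On its support, $|f-\ell_L|\le C(1+4C^2)\rho^2=:1/\lambda$. Since $\cos1>1/2$, (3) gives
$$\int\chi_L\,d\nu\le2\operatorname{Re}\int\chi_Le^{-i\lambda(f-\ell_L)}d\nu\lesssim\lambda^{-s/2}\lesssim\rho^s.$$
Summing over the planes gives $r^d\lesssim\nu(B_r)\lesssim r^{A(s-k)}$. This is false for small $r$. ∎

**Proof of Corollary B.** The linear surjection $(x,y)\mapsto(x,\omega\cdot y)$ maps $M$ onto the graph of $\omega\cdot F$. Pushing a measure forward by a linear surjection preserves Fourier decay, so Theorem A gives the upper bound.

For the lower bound, suppose that $\operatorname{rank}D^2(\omega\cdot F)(x_0)\ge k$ for all $\omega\ne0$. For each unit vector $(\eta,\omega)$, the phase $\eta\cdot x+\omega\cdot F(x)$ either has nonzero gradient at $x_0$, or has a Hessian that is nondegenerate on some $k$-dimensional subspace. Integration by parts, or stationary phase in those $k$ variables, gives decay $\lambda^{-k/2}$. This holds uniformly for nearby directions when the amplitude is supported near $x_0$. Compactness of the sphere finishes the proof. ∎

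**Proof of Proposition E.** Let $\lambda_j=2^{j!}$, $a_j=j^{-2}\lambda_j^{-m}$, and
$$f(x)=|x|^2+\sum_{i\ge1}a_i\cos(\lambda_ix_1).$$
Then $f\in C^m$, and $D^2f>0$ because $\sum j^{-2}<2$. Define $f_j$ in the same way, summing only over $i<j$. On the graph of $f$ we have $x_{d+1}-f_j(x)=a_j(\cos(\lambda_jx_1)+o(1))$.

Suppose that a compactly supported probability measure $\mu$ on the graph has $|\hat\mu(\xi)|\lesssim|\xi|^{-\gamma}$ with $m<\gamma\le d+1$. Since $\int\cos(2\lambda_jx_1)\,d\mu\to0$,
$$\int(x_{d+1}-f_j(x))\cos(\lambda_jx_1)\,d\mu=a_j\big(\tfrac12+o(1)\big).$$
By Lemma 2.1(a), the left side is $O(\lambda_{j-1}^{N_0}\lambda_j^{-\gamma})=o(a_j)$, a contradiction. ∎

## 4. Smooth measures on subanalytic sets

### 4.1 Tools

A *subanalytic family* is the family of fibres of a subanalytic set. A function is *constructible* if it is a polynomial in subanalytic functions and logarithms of positive subanalytic functions. We use the following known results.

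**(T1) Cell decomposition** [DM]. The total space of a subanalytic family is a finite union of cells. After a permutation of coordinates, the nonempty fibres of each cell are
$$S_\theta=\Phi_\theta(U_\theta),\qquad\Phi_\theta(x)=(x,F_\theta(x)),$$
where $U_\theta\subset\mathbb R^d$ is open, $F_\theta$ is analytic, and everything is jointly subanalytic in $(\theta,x)$. We call $(S_\theta)$ a *family of $d$-graphs*. In particular, subanalytic sets are $\sigma$-compact. The boundary of a subanalytic subset of $\mathbb R^d$ has dimension less than $d$.

**(T2) Integration** [CM, Theorem 1.3]. If $F(z,y)$ is constructible and is integrable in $y$ for every $z$, then $\int F(z,y)\,dy$ is constructible.

**(T3) O-minimality** [DM]. Constructible functions are definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. Every definable subset of $\mathbb R$ is a finite union of points and intervals. In a definable family of functions of one variable, the number of intervals of monotonicity is bounded.

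**(T4) Expansions.** Let $F$ be constructible on $Z\times(1,\infty)$ and let $N>0$. There is a finite subanalytic partition of $Z$ such that, on each piece $C$,
$$F(z,t)=\sum_ic_i(z)\,t^{e_i}(\log t)^{j_i}+O(t^{-N})\qquad(t\to\infty),$$
uniformly on compact subsets of $C$. The sum is finite and the pairs $(e_i,j_i)$ are distinct. Each $c_i$ is a polynomial in continuous subanalytic functions on $C$ and logarithms of positive such functions.

This follows from the preparation theorem of Lion and Rolin [LR]; see [CM, Theorem 2.4, Remark 2.5, Lemma 2.6]. Piecewise, and for $t>t_0(z)$, that theorem writes each subanalytic function occurring in $F$ as
$$g_0(z)\,t^e\,u\big(g_1(z),\dots,g_l(z),g_{l+1}(z)t^{-1/p}\big).$$
Here $t_0$ and the $g_i$ are continuous and subanalytic, and $u$ is analytic and nonzero near the compact closure of the range of its argument. Taylor expansion of $u$ and $\log|u|$ in the last variable gives (T4).

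**(T5) Resolution** [BM, Theorem 0.1 and §4]. A compact subanalytic set is the analytic image of a compact analytic manifold of the same dimension. An analytic function that vanishes identically on no component becomes locally a monomial times a unit after a proper analytic surjection which is generically a local isomorphism.

### 4.2 A constructible substitute for the Fourier transform

Let $\phi=(d/du)^n(1-u^2)_+^{n+3}$. This function is semialgebraic, $C^2$ and compactly supported. It satisfies $|\hat\phi(v)|\lesssim\min(|v|^n,|v|^{-2})$. Also $\hat\phi(-1)\ne0$, because $\cos u>0$ on $[-1,1]$. For a compactly supported signed measure $\sigma$ and $y=(\xi,\tau)\in\mathbb R^n\times\mathbb R$, put
$$T\sigma(y)=\int\phi(\xi\cdot z-\tau)\,d\sigma(z).$$

**Lemma 4.1.** *(a) If $|\hat\sigma(\xi)|\le B|\xi|^{-\gamma}$ for all $\xi\neq0$, with $0\le\gamma\le n$, then $|T\sigma(\xi,\tau)|\lesssim B|\xi|^{-\gamma}$.*

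*(b) Suppose that $\sigma$ ranges over a family for which $T\sigma(y)$ is jointly constructible in $y$ and the parameters. Then $|\hat\sigma(\xi)|\lesssim\sup_\tau|T\sigma(\xi,\tau)|$, uniformly in the family.*

*Proof.* (a) Fourier inversion gives $|T\sigma(\xi,\tau)|\le\int|\hat\phi(v)||\hat\sigma(-v\xi)|\,dv$.

(b) We have $\hat\phi(-1)\hat\sigma(\xi)=\int e^{-i\tau}T\sigma(\xi,\tau)\,d\tau$. After integration by parts, this is bounded by the total variation of $T\sigma(\xi,\cdot)$. By (T3), that variation is at most a constant times the supremum. ∎

The use of monotonicity in (b) comes from the stationary set method of Basu, Guo, Zhang and Zorin-Kranich [BGZZ].

### 4.3 Rational exponents

For general results on suprema of constructible functions, see [BSV]. We give a direct proof of what we need.

**Lemma 4.2.** *Let $I:\mathbb R^N\to\mathbb R$ be bounded, Lipschitz and constructible. Then $\gamma^*(I)=\sup\{\gamma\ge0:I(y)=O(|y|^{-\gamma})\}$ is rational or infinite.*

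*Proof.* Put $J(z)=I(z/|z|^2)$ for $0<|z|<1$. Up to a null set, the unit ball is a finite union of open subanalytic sets $\Omega$ on each of which $J$ is a polynomial in $f_j$, $1/f_j$ and $\log f_j$. Here the $f_j:\Omega\to(0,1]$ are finitely many continuous subanalytic functions.

Apply (T5) to the closure of the graph of $(f_j)_j$. We obtain a compact $N$-manifold and an analytic map $\pi$ from it onto $\overline\Omega$. Discard the components on which $\pi$ everywhere has rank less than $N$; their images are null. On the remaining components, preimages of null sets are null, so each $f_j\circ\pi$ agrees almost everywhere with an analytic function. By (T5), applied to their product with $|\pi|^2$, we may assume that these functions and $|\pi|^2$ are locally monomials times units.

We thus get finitely many charts $u\in[-1,1]^N$, whose images cover almost all of the ball, in which almost everywhere
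$$|\pi(u)|\asymp|u^\kappa|,\qquad J(\pi(u))=u^{e}\sum_\beta A_\beta(u)\prod_i(\log|u_i|)^{\beta_i}.$$
Here $\kappa\in\mathbb Z_{\ge0}^N$, $e\in\mathbb Z^N$, the sum is finite, and the $A_\beta$ are analytic. Ignore charts in which all $A_\beta$ vanish. In the others, choose $e$ so that no $u_i$ divides all the $A_\beta$.

Suppose that $|J(z)|\lesssim|z|^\gamma$. Fix $i$, fix nonzero values of the other coordinates, and let $u_i\to0$. The sum over $\beta$ is then a polynomial in $\log|u_i|$ plus $o(1)$. This polynomial is nonzero for some choice of the other coordinates. Indeed, monomials in the logarithms are linearly independent over analytic germs, as analytic continuation around the coordinate hyperplanes shows. Hence $e_i\ge\gamma\kappa_i$.

Taking $\gamma=0$ shows that all $e_i\ge0$. We also get $\gamma^*(I)\le\gamma_0$, where $\gamma_0\in\mathbb Q\cup\{\infty\}$ is the minimum of $e_i/\kappa_i$ over all charts and all $i$ with $\kappa_i>0$.

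Conversely, let $0\le\gamma\le\gamma_0$ be finite. In every chart, $|\pi|^{-\gamma}|J\circ\pi|$ is bounded by a polynomial in the $|\log|u_i||$. Since $\pi$ has bounded Jacobian, $|z|^{-\gamma}J\in L^q$ for every $q<\infty$. Equivalently,
$$\int_{|y|>1}|y|^{q\gamma-2N}|I(y)|^q\,dy<\infty.$$
We have $|I|\ge|I(y)|/2$ on a ball of radius $\asymp|I(y)|$ about $y$. So $|I(y)|^{q+N}\lesssim|y|^{2N-q\gamma}$ for large $y$. Letting $q\to\infty$ gives $\gamma^*(I)\ge\gamma$. Thus $\gamma^*(I)=\gamma_0$. ∎

From now on let $a(x)=(1-|x|^2)_+^{N_0+1}$, a semialgebraic $C^{N_0}$ function on $\mathbb R^d$.

**Proposition 4.3.** *In a family of $d$-graphs with $1\le d<n$, the numbers $s(S_\theta)$ take finitely many values, all rational. Each $s(S_\theta)$ is attained by a smooth measure on $S_\theta$.*

*Proof.* For $\overline B(p,r)\subset U_\theta$, let $\sigma=\sigma_{\theta,p,r}$ be the image of $a((x-p)/r)\,dx$ under $\Phi_\theta$. By (T2), $T\sigma(y)$ is jointly constructible. For fixed $\sigma$ it is bounded and Lipschitz, and it vanishes unless $|\tau|\lesssim1+|\xi|$. By Lemmas 4.1 and 4.2,
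$$\dim_F\sigma=\min(n,2\gamma^*(T\sigma))\in\mathbb Q.$$
The definition of $\gamma^*$ is a first-order formula in $\mathbb R_{\rm an,exp}$. So these values form a definable subset of $\mathbb R$ contained in $\mathbb Q$, which is finite by (T3).

By Lemma 2.1(a), a smooth measure whose density is positive over $\overline B(p,r)$ has Fourier dimension at most $\dim_F\sigma_{\theta,p,r}$. A smooth measure supported over $B(p,r)$ has Fourier dimension at least $\dim_F\sigma_{\theta,p,r}$. Hence $s(S_\theta)=\max_{p,r}\dim_F\sigma_{\theta,p,r}$, and this value is attained by a smooth measure. ∎

## 5. Measures that decay faster than smooth measures

The next proposition is the main step towards Theorem C. As in [FHK] and [Z2], we average test functions over base points. Here we have no symmetry and no normal form for the phases. Instead, we weight each test function by a high odd power of its integral against Lebesgue measure. The average is then positive in a weak sense, and (T4) makes it pointwise positive outside a lower-dimensional set.

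**Proposition 5.1.** *Let $(S_\theta)$ be a family of $d$-graphs with $1\le d<n$, and let $\varepsilon>0$. There is a subanalytic family of sets $Z_{\theta,\zeta}\subset S_\theta$ of dimension less than $d$ with the following property. If $\mu\in\mathcal M(S_\theta)$ and $\dim_F\mu>s(S_\theta)+\varepsilon$, then $\operatorname{spt}\mu$ is covered by countably many of the $Z_{\theta,\zeta}$.*

*Proof.* We suppress $\theta$ where possible. Fix an integer $q$, large in terms of $n$ and $\varepsilon$ only. Put $m=2nq$. For $t>1$ put $r=t^{-1/q}$, so that $r^{m/2}=t^{-n}$.

*Step 1: the averages.* Let $\mathbb E_y$ denote the Lebesgue average over
$$Y_t=\{(\xi,\tau):t/2\le|\xi|\le2t,\ |\tau|\le t^2\}.$$
For $x,p\in U$ and multi-indices $\alpha$, define
$$\phi_y(x)=\phi(\xi\cdot\Phi(x)-\tau),\qquad a_p^\alpha(x)=a\Big(\frac{x-p}r\Big)\Big(\frac{x-p}{\sqrt r}\Big)^\alpha,\qquad I_\alpha(p,y)=\int_U\phi_ya_p^\alpha\,dx.$$
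The last two also depend on $t$, and $|I_\alpha|\lesssim r^{|\alpha|/2}$. Put
$$K(x,p,t)=\sum_{|\alpha|<m}\mathbb E_y\big[I_\alpha(p,y)^{2q-1}\phi_y(x)\big]\,a_p^\alpha(x).$$
The two marginals of $K$ are
$$W(p,t)=\int_UK\,dx=\sum_{|\alpha|<m}\mathbb E_y\,I_\alpha(p,y)^{2q}\ \ge0,\qquad G(x,t)=\int_UK\,dp.$$
All these integrals have bounded integrands with bounded support. By (T2), $W$ and $G$ are constructible, jointly with $\theta$.

For $\psi\in C_c^\infty(U)$, Taylor's theorem gives
$$\psi\,a_p^\alpha=\sum_{|\beta|<m}\frac{\partial^\beta\psi(p)}{\beta!}\,r^{|\beta|/2}a_p^{\alpha+\beta}+O(r^m)\,a_p^0. \tag{4}$$

*Step 2: the exceptional set.* Apply (T4) to $W$ and $G$ with error $O(t^{-2nq})$, using a common partition of $\{(\theta,x):x\in U_\theta\}$ into pieces $C$. Let $E_\theta$ be the set of points of $U_\theta$ that lie on the boundary, in $\mathbb R^d$, of one of the following sets:

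- a fibre $C_\theta$;
- the zero set in $C_\theta$ of a coefficient $c_i(\theta,\cdot)$ in the expansion of $W$.

These zero sets need not be subanalytic, but locally they belong to a single subanalytic family. To see this, write $c_i=P(g,\log g_1,\dots,\log g_l)$, where $P$ is a polynomial, $g$ is a tuple of continuous subanalytic functions, and $g_1,\dots,g_l>0$. The sets
$$N_{\theta,u,w}=\Big\{x\in C_\theta:\ \tfrac12<g_j/w_j<2\ \text{for all }j\le l,\ \ P\big(g,(u_j+\log(g_j/w_j))_{j\le l}\big)=0\Big\}$$
form a subanalytic family, because $\log$ is subanalytic on $[1/2,2]$. Near any interior point of $C_\theta$, the zero set of $c_i$ coincides with $N_{\theta,\log w,w}$ for some $w\in\mathbb Q_{>0}^l$.

So $E_\theta$ is covered by countably many of the sets $U_\theta\cap\partial C_\theta$ and $U_\theta\cap\partial N_{\theta,u,w}$. Let the $Z_{\theta,\zeta}$ be the images under $\Phi_\theta$ of all sets of these two forms. They form a subanalytic family and have dimension less than $d$.

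Now let $\mu=\Phi_*\nu$ be as in the statement. Choose $\gamma$ with $s(S)+\varepsilon<2\gamma\le n$ and $|\hat\mu(\xi)|\lesssim|\xi|^{-\gamma}$. It suffices to show that $\operatorname{spt}\nu\subset E$.

Suppose that $x_0\in\operatorname{spt}\nu\setminus E$. Choose an open ball $V\ni x_0$ whose closure lies in one $C_\theta$, and on which each $c_i$ is either identically zero or nowhere zero. Put $\gamma'=\gamma-(N_0+1)/q$, which is positive for large $q$. From now on $t$ is large, and $C_n$ denotes constants depending only on $n$.

*Step 3: $\sup_VW(\cdot,t)$ is not $O(t^{-2q\gamma'})$.* Suppose it is. For $p\in V$ and $|\alpha|<m$, the functions $I_\alpha(p,\cdot)$ are uniformly bounded and uniformly Lipschitz. When $|\xi|=t$ they vanish unless $|\tau|\lesssim t$. Since $|Y_t|\asymp t^{n+2}$, integrating over a ball of radius $\asymp|I_\alpha(p,y)|$ gives, for $|\xi|=t$,
$$t^{-n-2}|I_\alpha(p,y)|^{2q+n+1}\lesssim W(p,t)\lesssim t^{-2q\gamma'}.$$
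Hence $\sup_\tau|I_\alpha(p,\xi,\tau)|\lesssim t^{-\gamma+C_n/q}$. By Lemma 4.1(b), the same bound holds for $\int e^{-i\xi\cdot\Phi}a_p^\alpha\,dx$.

Let $\psi\in C_c^\infty(V)$. For small $r$, the integral $\int_V\psi(x)a_p^0(x)\,dp$ is a fixed positive multiple of $r^d\psi(x)$. So (4) with $\alpha=0$ gives
$$\Big|\int e^{-i\xi\cdot\Phi}\psi\,dx\Big|\lesssim r^{-d}t^{-\gamma+C_n/q}+r^m\qquad(|\xi|=t).$$
Therefore $s(S)\ge2\gamma-C_n/q$, with a larger $C_n$. This contradicts the choice of $\gamma$ once $q>C_n/\varepsilon$.

It follows that the expansion of $W$ on $V$ has a leading term $c(x)\Lambda(t)$, where $\Lambda(t)=t^e(\log t)^j$, and
$$\Lambda(t)\gtrsim t^{-2q\gamma'},\qquad W/\Lambda\to c\ \text{ uniformly on }V. \tag{5}$$
The function $c$ is bounded and continuous on $V$. Since $W\ge0$ and $c$ has no zeros, $c>0$ on $V$. Hölder's inequality gives
$$\mathbb E_y|I_\alpha(p,y)|^{2q-1}\lesssim\Lambda^{1-1/(2q)}\lesssim t^{\gamma'}\Lambda\qquad(p\in V,\ |\alpha|<m). \tag{6}$$

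*Step 4: $G/\Lambda\to c$ uniformly on $V$.* Let $\psi\in C_c^\infty(V)$. For large $t$, the product $\psi a_p^\alpha$ vanishes unless $p\in V$. So
$$\int G\psi\,dx=\int_V\sum_{|\alpha|<m}\mathbb E_y\Big[I_\alpha^{2q-1}\int\phi_y\psi a_p^\alpha\,dx\Big]dp. \tag{7}$$
By (4), and because $|I_\beta|\lesssim t^{-n}$ for $|\beta|\ge m$, the inner integral equals
$$\psi(p)I_\alpha+O\big(\sqrt r\max_{|\beta|<m}|I_\beta|+t^{-n}\big).$$
Using (5), (6) and $\gamma'<n$, we get
$$\int G\psi\,dx=\int W\psi\,dp+O\big(\sqrt r\,\Lambda+t^{\gamma'-n}\Lambda\big)=\Lambda\Big(\int c\psi\,dx+o(1)\Big). \tag{8}$$

On $V$, the function $G-c\Lambda$ has a uniform expansion as in (T4), with continuous coefficients and error $o(\Lambda)$. Suppose its leading term were $c'(x)\Lambda'(t)$ with $c'\not\equiv0$ and $\Lambda'\gtrsim\Lambda$. Then any $\psi$ with $\int c'\psi\ne0$ would contradict (8). Hence $G-c\Lambda=o(\Lambda)$ uniformly on $V$.

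*Step 5: testing against $\nu$.* Choose $0\le\psi\in C_c^\infty(V)$ with $\psi(x_0)>0$. By Step 4,
$$\Lambda^{-1}\int G\psi\,d\nu\ \longrightarrow\ \int c\psi\,d\nu>0.$$
On the other hand, $\|\psi a_p^\alpha\|_{C^{N_0}}\lesssim r^{-N_0}$. Lemmas 2.1(a) and 4.1(a) give
$$\Big|\int\phi_y\psi a_p^\alpha\,d\nu\Big|\lesssim t^{N_0/q-\gamma}\qquad(y\in Y_t).$$
Identity (7) also holds with $d\nu$ in place of $dx$. By (6),
$$\Lambda^{-1}\Big|\int G\psi\,d\nu\Big|\lesssim t^{\gamma'+N_0/q-\gamma}=t^{-1/q}\to0.$$
This contradiction shows that $\operatorname{spt}\nu\subset E$. ∎

**Proof of Theorem C.** If $X$ has interior, use a bump function on a ball. If $\dim_FX=0$, use a point mass. The remaining case follows from the next claim, which we prove by induction on $d<n$.

> Let $(X_\theta)$ be a subanalytic family of sets of dimension at most $d$. Let $\Theta'$ be an arbitrary set of parameters with $s^*=\sup_{\theta\in\Theta'}\dim_FX_\theta>0$. Then $s^*$ is rational, and it is the Fourier dimension of a smooth measure on an analytic submanifold contained in some $X_\theta$ with $\theta\in\Theta'$.

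For $d=0$ the claim is vacuous, since finite sets have Fourier dimension $0$. Let $d\ge1$. By (T1), Lemma 2.1(b) and the inductive hypothesis, we may assume that $(X_\theta)=(S_\theta)$ is a family of $d$-graphs.

By Proposition 4.3, the maximum $s_0=\max_{\theta\in\Theta'}s(S_\theta)$ exists, is rational, and is attained by a smooth measure. If $s_0=s^*$, we are done.

Otherwise choose $\varepsilon>0$ with $s_0+\varepsilon<s^*$. Proposition 5.1 and Lemma 2.1(b) give
$$s^*=\sup_{\theta\in\Theta',\,\zeta}\dim_FZ_{\theta,\zeta}.$$
The sets $Z_{\theta,\zeta}\subset S_\theta$ form a subanalytic family and have dimension less than $d$, so the inductive hypothesis applies. ∎

## 6. Analytic surfaces

Let $g\not\equiv0$ be an analytic germ at $0\in\mathbb R^2$ with $g(0)=0$, $\nabla g(0)=0$ and height $h$. We use two classical results.

- **Varchenko [Va].** If $\gamma>1/h$, then every neighbourhood of $0$ supports a smooth $\psi$ for which $\int e^{i\lambda g}\psi\,dx$ is not $O(\lambda^{-\gamma})$.
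- **Karpushkin [Ka].** If $\gamma<1/h$, then $\int e^{i\lambda(g+g')}\psi\,dx=O(\lambda^{-\gamma})$ for smooth $\psi$ supported near $0$. The bound is uniform over real-analytic $g'$ that are sufficiently small on a fixed complex neighbourhood of $0$.

**Proof of Corollary D.** By Varchenko's theorem and Lemma 2.1(a), a smooth measure on $M$ with positive density at $p$ has Fourier dimension at most $2/\sup_\omega h(p,\omega)$. Conversely, apply Karpushkin's theorem near the normal directions at $p$, and integrate by parts near the other directions. By compactness of the sphere, smooth measures supported near $p$ come arbitrarily close to this bound. Hence $s(M)=2/\inf_p\sup_\omega h(p,\omega)$.

The manifold $M$ is a countable union of compact subanalytic sets. By Lemma 2.1(b) and Theorem C, $\dim_FM$ is the supremum of $s(S)$ over analytic submanifolds $S\subset M$. Points contribute $0$, and open subsets contribute at most $s(M)$.

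It remains to consider a smooth measure $\sigma$ with $\dim_F\sigma>0$ on an analytic curve in $M$. By Lemma 2.1(a), no arc on which its density is positive lies in a hyperplane. So the Wronskian of the curve is nonzero at some point $p$ of such an arc. Localizing near $p$ and using the result for nondegenerate curves [De] gives $\dim_F\sigma\le2/n$.

Near $p$, the surface $M$ is foliated by nondegenerate curves. Van der Corput's lemma and Fubini's theorem then give $s(M)\ge2/n\ge\dim_F\sigma$. Thus $\dim_FM=s(M)$. ∎

**Example.** Let $M=\{(x,y,x^2+y^3,y^2+x^3)\}\subset\mathbb R^4$. The normal height functions at $(x,y)$ are
$$(\omega_1+3\omega_2x)u^2+\omega_2u^3+(\omega_2+3\omega_1y)v^2+\omega_1v^3,\qquad(\omega_1,\omega_2)\neq0 .$$
At the origin, each is nondegenerate or equivalent to $u^3\pm v^2$, so its height is at most $6/5$. At every point, the choice $(\omega_1,\omega_2)=(-3x,1)$ gives height at least $6/5$. Therefore $\dim_FM=5/3$.
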